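\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,booktabs}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\tp}{^{\intercal}}

\title{Student's distribution as a finite-sample bound for
heteroskedasticity-robust $t$-statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper gives closed-form critical values with which the Eicker--White
$t$-test and its cluster-robust version control size in finite samples, when
the errors are Gaussian with arbitrary unknown variances. At all two-sided
levels up to $0.083$, the statistic multiplied by $\sqrt{1-h}$ is dominated by
Student's distribution with $1/h-1$ degrees of freedom, where $h$ is a leverage
computed from the design. This extends a theorem of Bakirov and Sz\'ekely from
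the sample mean to linear regression. We also settle the Behrens--Fisher problem
with variances that differ within samples, at the same levels, for any number of
samples of any sizes. Ibragimov and M\"uller had treated two samples of size at
most $50$ with the aid of a computer. The proofs write the tail of a ratio of
quadratic forms as an integral of a joint moment generating function, and bound
the resulting determinant from below. The range of levels cannot be enlarged
beyond $0.08326\ldots$.
\end{abstract}

\section{Introduction.}\label{sec:intro}

Our aim is to find critical values for robust $t$-statistics which are valid at
every sample size and for every pattern of heteroskedasticity. We first describe
the problem and what is known about it. We then state the answer and explain how
it is derived.

Consider the regression $\mathbf y=X\beta+\varepsilon$, where $X$ is nonrandom
and has full column rank. The observations are split into clusters
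$g=1,\dots,G$. The error vectors $\varepsilon_g$ of the clusters are independent
and centered Gaussian, with unknown and unrestricted covariance matrices
$\Sigma_g$. Let $\hat\beta$ be the least squares estimator and
$\hat\varepsilon$ the vector of residuals. For a vector $a\ne0$, put
$\mathbf w=X(X\tp X)^{-1}a$. Inference on $a\tp\beta$ is usually based on
\begin{equation}\label{eq:white}
 \hat t=\frac{a\tp(\hat\beta-\beta)}{\sqrt{\hat V}},
 \qquad \hat V=\sum_{g=1}^G(\mathbf w_g\tp\hat\varepsilon_g)^2,
\end{equation}
where the subscript $g$ selects the rows of cluster $g$. The variance estimator
is that of Liang and Zeger \cite{LZ}. When each cluster is one observation, it
is that of Eicker \cite{Eicker} and White \cite{White}. The normal critical
values which are customary for $\hat t$ have only an asymptotic justification.
The degrees-of-freedom corrections of \cite{BM,IK} are approximations computed
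under a working model for the variances.

Exact results are few. For the sample mean of $n$ independent Gaussian
observations with arbitrary variances, Bakirov and Sz\'ekely \cite{BS} proved
that Student's test with $n-1$ degrees of freedom remains valid at two-sided
levels up to
\[
 \alpha_0:=P(|Z|>\sqrt3)=0.08326\ldots,\qquad Z\sim\mathcal N(0,1).
\]
Their theorem underlies the method of Ibragimov and M\"uller \cite{IM10}. The
next simplest design, the comparison of two means, has resisted a complete
treatment. Mickey and Brown \cite{MB} showed that $\min(n_1,n_2)-1$ degrees of
freedom suffice if the variance is constant within each sample. For unrestricted
variances, Bakirov \cite{Bakirov} reached the same conclusion at sufficiently
small levels. Ibragimov and M\"uller \cite{IM16} established it for
$n_1,n_2\le50$ and a grid of levels up to $0.083$, by a partly numerical
argument, leaving general sample sizes open.

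For general designs, P\"otscher and Preinerstorfer \cite{PP} gave conditions
under which a finite size-controlling critical value exists, and they compute it
by numerical maximization over the variances. Hansen \cite{Hansen} showed that
no single critical value works for $\hat t$ over all designs, whereas a
jackknife version of $\hat t$ is always dominated by the Cauchy distribution.
The latter bound gives the $5\%$ critical value $12.7$, however large the
sample. To our knowledge, it has remained open whether the Bakirov--Sz\'ekely
theorem has a counterpart for regression, with degrees of freedom that can be
read off from the design.

We show that it does. Let $h$ be the largest leverage of the matrix whose $g$-th
row is $\mathbf w_g\tp X_g$. Suppose that $h<1$, and put $\nu=1/h-1$. Then,
whatever the $\Sigma_g$,
\begin{equation}\label{eq:announce}
 P\bigl(\sqrt{1-h}\;|\hat t|>x\bigr)\le P(|T_\nu|>x)
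 \qquad\text{for all }x\ge\sqrt{3+2/\nu},
\end{equation}
where $T_\nu$ has Student's distribution. This range of $x$ covers every level
up to $\alpha_0$. We obtain the corresponding bound for comparisons of means as
well, with no restriction on the number or the sizes of the samples.

The method has a parallel in the work of Ernst, Huang and Viens \cite{EHV} on Yule's
``nonsense correlation'' for Gaussian random walks, which builds on \cite{ERZ}.
They express the moments of a ratio of quadratic forms as integrals of the joint
moment generating function (mgf) of those forms. The mgf is a power of a
determinant, and they control negative moments by bounding this determinant from
below, using the positivity of its coefficients. Like them, we study a ratio through a determinant, here for a tail
probability. The integral needed here is of the type used for the sample mean in
\cite{BS}.

In \cite{EHV} the determinant can be computed. Ours depends on the design and on
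all the unknown variances, and two new steps take the place of the computation.
The first is an expansion in principal minors. It turns a deterministic bound on
the statistic at \emph{sparse} error vectors into a differential inequality for
the determinant, valid for all variances at once. The second is a change of
variables after which Jensen's inequality replaces the whole spectrum by a
single point. What remains is a Student tail with a fractional number of degrees
of freedom. The theorem of \cite{BS} is not used.

Section \ref{sec:notation} sets up the notation and the condition on sparse
vectors. Section \ref{sec:mgf} derives the integral formula. Section
\ref{sec:bound} proves the general inequality, Theorem \ref{thm:main}. Section
\ref{sec:app} deduces \eqref{eq:announce} (Theorem \ref{thm:reg}) and the
Behrens--Fisher bound (Theorem \ref{thm:BF}), and discusses sharpness. Section
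\ref{sec:future} lists some remaining questions. Two calculus arguments are
placed in the Appendix.

\section{Notation.}\label{sec:notation}

Fix a real number $q>1$ and write $\nu=q-1$. We denote by $T_\nu$ a Student
variable with $\nu$ degrees of freedom, and define $t_{\nu,\alpha}$ by
$P(|T_\nu|>t_{\nu,\alpha})=\alpha$. The letters $Z,Z_0,Z_1,\dots$ stand for
independent standard Gaussian variables.

Let $Y=(Y_1,\dots,Y_n)\tp$ have independent coordinates
$Y_i\sim\mathcal N(0,\sigma_i^2)$, with $\sigma_i\ge0$. Given $c\in\mathbb R^n$
and a positive semidefinite $n\times n$ matrix $A$, put $B=\nu A+cc\tp$ and
\[
 N=c\tp Y,\qquad V=Y\tp AY,\qquad W=Y\tp BY=\nu V+N^2 .
\]
The statistic of interest is $N/\sqrt V$. To avoid dividing by zero, we always
read $\{|N|/\sqrt V>x\}$ as $\{N^2>x^2V\}$, and likewise for $\hat t$. For
$x>0$,
\begin{equation}\label{eq:R}
 \{N^2>x^2V\}=\{qN^2>RW\},\qquad\text{where}\quad R:=\frac{qx^2}{\nu+x^2}.
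\end{equation}

Let $|y|_0$ be the number of nonzero coordinates of $y$. We say that $(c,A)$
satisfies the \emph{sparse bound of order $q$} if
\begin{equation}\label{eq:sparse}
 (q-|y|_0)\,(c\tp y)^2\le\nu\,|y|_0\;y\tp Ay\qquad\text{for all }y\in\mathbb R^n,
\end{equation}
or equivalently $q(c\tp y)^2\le|y|_0\,y\tp By$. This restricts only the vectors
with $|y|_0<q$. It says that the squared statistic is at most $m\nu/(q-m)$ at
vectors with $m$ nonzero coordinates. For integer $q$, this is the largest value
which the squared one-sample $t$-statistic of $q$ observations takes at such
vectors.

Finally, let $\Delta=\mathrm{diag}(\sigma_1,\dots,\sigma_n)$,
$B_\sigma=\Delta B\Delta$ and $c_\sigma=\Delta c$. For $z\ge0$ define
\[
 d(z)=\det(I+zB_\sigma),\qquad
 \mu(z)=qz\,c_\sigma\tp(I+zB_\sigma)^{-1}c_\sigma .
\]
For $S\subset\{1,\dots,n\}$, we write $B_S$ for the principal submatrix of $B$
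indexed by $S$ and $c_S$ for the corresponding subvector of $c$. We also put
$\sigma_S^2=\prod_{i\in S}\sigma_i^2$.

\section{From the joint moment generating function to the tail.}\label{sec:mgf}

This section expresses the probability of \eqref{eq:R} through $d$ and $\mu$.
The sparse bound is not needed yet. For $z,w\ge0$, the joint mgf of $W$ and
$qN^2$ is
\[
 E\bigl[e^{-(zW+wqN^2)/2}\bigr]=D(z,w)^{-1/2},\qquad
 D(z,w):=\det(I+zB_\sigma+wq\,c_\sigma c_\sigma\tp).
\]
The last term in the determinant has rank at most one. Hence, for $z>0$ and
every real $w$,
\begin{equation}\label{eq:D}
 D(z,w)=d(z)\Bigl(1+\frac wz\,\mu(z)\Bigr).
\end{equation}
We record the spectral form of $\mu$.

\begin{lemma}\label{lem:spectral}
Let $u_1,\dots,u_r$ be the positive eigenvalues of $B_\sigma$. There are numbers
$\tau_j\ge0$ such that
\[
 \mu(z)=\sum_{j=1}^r\tau_j\frac{zu_j}{1+zu_j},\qquad
 \tau:=\sum_{j=1}^r\tau_j\le q,\qquad qN^2\le\tau W\ \text{ a.s.}
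\]
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_r$ be corresponding orthonormal eigenvectors. Since
$B_\sigma-c_\sigma c_\sigma\tp$ is positive semidefinite, $c_\sigma$ lies in
their span. The first assertion therefore holds with
$\tau_j=q(c_\sigma\tp e_j)^2/u_j$. For $v=\sum_ju_j^{-1}(c_\sigma\tp e_j)e_j$,
\[
 (\tau/q)^2=(c_\sigma\tp v)^2\le v\tp B_\sigma v=\tau/q,
\]
which gives the second. The pair $(qN^2,W)$ has the law of
$\bigl((\sum_j\sqrt{\tau_ju_j}\,Z_j)^2,\sum_ju_jZ_j^2\bigr)$, so the third is
the Cauchy--Schwarz inequality.
\end{proof}

Introduce the probability measure
\[
 \omega(ds)=\frac{ds}{\pi\sqrt s\,(1+s)}\qquad\text{on }(0,\infty).
\]
We shall use Craig's formula \cite{Craig} in the form
\begin{equation}\label{eq:craig}
 P(Z^2>v)=\int_0^\infty e^{-(1+s)v/2}\,\omega(ds),\qquad v\ge0 .
\end{equation}
To verify it, note that both sides vanish at infinity and have derivative
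$-e^{-v/2}/\sqrt{2\pi v}$. When $v$ is replaced by an independent random
variable, the right-hand side becomes an integral of the mgf of that variable.
For instance,
\begin{equation}\label{eq:student}
 P(|T_\nu|>x)=\int_0^\infty\Bigl(1+\frac{(1+s)x^2}{\nu}\Bigr)^{-\nu/2}\omega(ds).
\end{equation}
Although $N$ and $V$ are dependent, a similar formula holds for them.

\begin{proposition}\label{prop:tail}
If $\tau\le R$, then $P(qN^2>RW)=0$. If $\tau>R$, let $z_0>0$ be the unique
solution of $\mu(z_0)=R$, and put $z_s=(1+s)z_0$. Then
\begin{equation}\label{eq:tail}
 P(qN^2>RW)=\int_0^\infty
 \Bigl(d(z_s)\,\frac{\mu(z_s)-R}{Rs}\Bigr)^{-1/2}\omega(ds).
\end{equation}
\end{proposition}

\begin{proof}
The first case follows from Lemma \ref{lem:spectral}. In the second, $\mu$
increases strictly from $0$ to $\tau$, so $z_0$ is well defined. In standard
Gaussian coordinates, the quadratic form $qN^2/R-W$ has the matrix
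$C=(q/R)c_\sigma c_\sigma\tp-B_\sigma$. This matrix is negative semidefinite on
a hyperplane, so it has at most one positive eigenvalue. By \eqref{eq:D},
\[
 \det(I-zC)=D(z,-z/R)=d(z)\bigl(1-\mu(z)/R\bigr).
\]
Thus $1/z_0$ is an eigenvalue of $C$. Write the others as
$-\lambda_1,\dots,-\lambda_{n-1}$, with $\lambda_j\ge0$. Conditioning on
$Z_1,\dots,Z_{n-1}$ and applying \eqref{eq:craig}, we get
\[
 P(qN^2>RW)=P\Bigl(Z_0^2>z_0\sum_j\lambda_jZ_j^2\Bigr)
 =\int_0^\infty\prod_j(1+z_s\lambda_j)^{-1/2}\,\omega(ds).
\]
Since $\det(I-z_sC)=-s\prod_j(1+z_s\lambda_j)$, this is \eqref{eq:tail}.
\end{proof}

\section{Comparison with Student's distribution.}\label{sec:bound}

By Proposition \ref{prop:tail}, an upper bound for the tail will follow from a
lower bound for $d$. We derive one from the sparse bound, and then remove the
dependence on the spectrum.

\subsection{A lower bound for the determinant.}

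\begin{lemma}\label{lem:det}
Suppose that $(c,A)$ satisfies the sparse bound of order $q$. Then
$zd'(z)-\mu(z)d(z)$ is a polynomial in $z$ with nonnegative coefficients.
Consequently,
\begin{equation}\label{eq:dlower}
 d(z)\ge\prod_{j=1}^r(1+zu_j)^{\tau_j},\qquad z\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For nonempty $S$, put $\gamma_S=q\,c_S\tp\mathrm{adj}(B_S)\,c_S$, where
$\mathrm{adj}$ denotes the adjugate. For all real $z$ and $w$,
\begin{equation}\label{eq:minor}
 \det(zB_S+wq\,c_Sc_S\tp)=z^{|S|}\det B_S+wz^{|S|-1}\gamma_S .
\end{equation}
Expanding $D$ in principal minors gives
\[
 D(z,w)=1+\sum_{S\ne\emptyset}\sigma_S^2
 \bigl(z^{|S|}\det B_S+wz^{|S|-1}\gamma_S\bigr).
\]
Comparing the terms of degree zero and one in $w$ with \eqref{eq:D}, we find
\[
 zd'(z)-\mu(z)d(z)
 =\sum_{S\ne\emptyset}\sigma_S^2\,z^{|S|}\bigl(|S|\det B_S-\gamma_S\bigr).
\]
The sparse bound gives $q(c\tp y)^2\le|S|\,y\tp By$ for every $y$ supported in
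$S$. In other words, $B_S-(q/|S|)c_Sc_S\tp$ is positive semidefinite. By
\eqref{eq:minor} its determinant is $\det B_S-\gamma_S/|S|$, so every term in
the last sum is nonnegative.

It follows that $(\log d)'(z)\ge\mu(z)/z=\sum_j\tau_ju_j/(1+zu_j)$. Integration
from $0$, where $d(0)=1$, yields \eqref{eq:dlower}.
\end{proof}

The inequality $zd'\ge\mu d$ has a statistical meaning. Differentiating the
joint mgf shows that it is equivalent to $E[(V-N^2)e^{-zW/2}]\ge0$. Thus $V$ has
no downward bias as an estimator of the variance of $N$, and this remains true
after the law of $Y$ is exponentially tilted by $W$.

\subsection{Reduction to a single eigenvalue.}

For real $k>\max(1,R)$, define
\begin{equation}\label{eq:Psi}
 \Psi(k,R)=\int_0^\infty\Bigl(\frac{k-R}{k+Rs}\Bigr)^{(k-1)/2}\omega(ds)
 =P\Bigl(T_{k-1}^2>\frac{R(k-1)}{k-R}\Bigr).
\end{equation}
The second equality is \eqref{eq:student}. With $R$ as in \eqref{eq:R}, we have
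$\Psi(q,R)=P(|T_\nu|>x)$. Note also that $R>1$ if and only if $x>1$.

\begin{proposition}\label{prop:jensen}
Suppose that $(c,A)$ satisfies the sparse bound of order $q$, and let $x>1$.
Then, for all $\sigma_1,\dots,\sigma_n$,
\[
 P(N^2>x^2V)\le\sup_{R<k\le q}\Psi(k,R).
\]
\end{proposition}

\begin{proof}
We may assume that $\tau>R$. With $z_0$ as in Proposition \ref{prop:tail}, set
\[
 p_j=\frac{z_0u_j}{1+z_0u_j}\in(0,1),\qquad \rho_j=\frac{\tau_jp_j}{R}.
\]
The equation $\mu(z_0)=R$ says that $\sum_j\rho_j=1$. Since
$1+z_su_j=(1+p_js)/(1-p_j)$, Lemmas \ref{lem:spectral} and \ref{lem:det} give
\[
 \frac{\mu(z_s)-R}{Rs}=\sum_j\rho_j\,\frac{1-p_j}{1+p_js},\qquad
 \log d(z_s)\ge R\sum_j\rho_j\,\frac1{p_j}\log\frac{1+p_js}{1-p_j}.
\]
For each $s>0$, the two functions
\[
 \frac{1-p}{1+ps}=\frac1s\Bigl(\frac{1+s}{1+ps}-1\Bigr)
 \qquad\text{and}\qquad
 \frac1p\log\frac{1+ps}{1-p}=\int_{-1}^s\frac{dv}{1+pv}
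\]
are convex in $p\in(0,1)$. Let $\bar p=\sum_j\rho_jp_j$ and $k=R/\bar p$.
Neither number depends on $s$. Applying Jensen's inequality to both sums, we
obtain
\[
 d(z_s)\,\frac{\mu(z_s)-R}{Rs}
 \ge\Bigl(\frac{1+\bar ps}{1-\bar p}\Bigr)^{k-1}
 =\Bigl(\frac{k+Rs}{k-R}\Bigr)^{k-1}.
\]
By \eqref{eq:R} and \eqref{eq:tail}, it follows that $P(N^2>x^2V)\le\Psi(k,R)$.
Here $k>R$ because $\bar p<1$. Moreover,
\[
 R^2=\Bigl(\sum_j\tau_jp_j\Bigr)^2\le\tau\sum_j\tau_jp_j^2\le qR\,\bar p,
\]
so that $k\le q$.
\end{proof}

\subsection{The main inequality.}

It remains to decide when the supremum is attained at $k=q$. This is a question
about Student's distribution alone.

\begin{lemma}\label{lem:mono}
If $k>1$ and $(3k-1)/(k+1)\le R<k$, then $\partial_k\Psi(k,R)>0$.
\end{lemma}

\begin{proof}
The proof is given in Appendix \ref{app:mono}.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $(c,A)$ satisfies the sparse bound of order $q=\nu+1>1$. Then, for
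all $\sigma_1,\dots,\sigma_n\ge0$,
\begin{equation}\label{eq:main}
 P(N^2>x^2V)\le P(|T_\nu|>x)\qquad\text{whenever }x\ge\sqrt{3+2/\nu}.
\end{equation}
This range contains $x=t_{\nu,\alpha}$ for every $0<\alpha\le\alpha_0$.
\end{theorem}

\begin{proof}
The condition on $x$ is equivalent to $R\ge(3q-1)/(q+1)$. The function
$(3k-1)/(k+1)$ increases with $k$, so Lemma \ref{lem:mono} applies at every
$k\in(R,q]$. The supremum in Proposition \ref{prop:jensen} is therefore
$\Psi(q,R)$, which proves \eqref{eq:main}.

For the last assertion, take $x^2=3+2/\nu$. Then
$1+x^2/\nu=(1+1/\nu)(1+2/\nu)<e^{3/\nu}$. By Bernoulli's inequality,
\[
 1+(1+s)x^2/\nu\le(1+x^2/\nu)^{1+s}<e^{3(1+s)/\nu}.
\]
Comparing \eqref{eq:student} with \eqref{eq:craig} gives
$P(|T_\nu|>x)>P(Z^2>3)=\alpha_0$, which is a case of an inequality of Wallace
\cite{Wallace}. Hence $t_{\nu,\alpha}>x$ for $\alpha\le\alpha_0$.
\end{proof}

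Because $Y$ and $-Y$ have the same law, one-sided tests are valid at levels up
to $\alpha_0/2$. By conditioning, the theorem also holds when the variances are
random, even if they depend on one another. It thus covers all Gaussian scale
mixtures, including independent Laplace, Student and symmetric stable errors.

\section{Robust $t$-statistics.}\label{sec:app}

We now verify the sparse bound for the statistics of Section \ref{sec:intro},
and then examine how much room is left in the results.

\subsection{Linear regression.}

Return to the model \eqref{eq:white}. Let $\Gamma$ be the matrix with rows
$\mathbf w_g\tp X_g$, $g=1,\dots,G$. These rows sum to $a\tp$, so $\Gamma\ne0$.
Let $H$ be the $G\times G$ orthogonal projection onto the column space of
$\Gamma$. It depends only on $X$, $a$ and the clusters. In general it differs
from the usual hat matrix of $X$, even when each cluster is one observation.

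\begin{theorem}\label{thm:reg}
Suppose that $\max_gH_{gg}\le h<1$, and put $\nu=1/h-1$. Then
\eqref{eq:announce} holds for all covariance matrices $\Sigma_1,\dots,\Sigma_G$.
In particular, for $0<\alpha\le\alpha_0$, the closed interval with endpoints
\[
 a\tp\hat\beta\pm t_{\nu,\alpha}\sqrt{\hat V/(1-h)}
\]
contains $a\tp\beta$ with probability at least $1-\alpha$.
\end{theorem}

\begin{proof}
The variables $Y_g=\mathbf w_g\tp\varepsilon_g$ are independent and centered
Gaussian, and $a\tp(\hat\beta-\beta)=\sum_gY_g$. Since
$\hat\varepsilon_g=\varepsilon_g-X_g(\hat\beta-\beta)$,
\[
 \hat V=\|Y-\Gamma(\hat\beta-\beta)\|^2\ge\min_b\|Y-\Gamma b\|^2=Y\tp(I-H)Y .
\]
It is therefore enough to apply Theorem \ref{thm:main} with
\[
 n=G,\qquad c=(1,\dots,1)\tp,\qquad A=\frac{I-H}{1-h},\qquad q=\frac1h .
\]
Note that $\nu A=q(I-H)$. Let $y$ have support $S$, with $|S|=m<q$. The largest
eigenvalue of the positive semidefinite matrix $H_S$ is at most its trace, which
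is at most $mh$. Hence
\[
 \nu m\,y\tp Ay\ge qm(1-mh)\|y\|^2=(q-m)\,m\|y\|^2\ge(q-m)(c\tp y)^2,
\]
by the Cauchy--Schwarz inequality. This is \eqref{eq:sparse}.
\end{proof}

For the mean of $n$ observations one may take $h=1/n$. Then
$\sqrt{1-h}\,\hat t$ is Student's statistic, and equality holds in
\eqref{eq:announce} for equal variances. So the bound cannot be improved, as a
function of $h$, at any $h=1/n$. Without clustering, the variance estimators
known as HC1, HC2 and HC3 are at least as large as $\hat V$, and the same
critical values are valid for them.

The theorem also bounds the error of the customary test.

\begin{corollary}
Let $0<\alpha<\alpha_0$, and let $z_\alpha$ be the two-sided normal critical
value. Along any sequence of designs with $\max_gH_{gg}\to0$,
\[
 \limsup\ \sup_{\Sigma_1,\dots,\Sigma_G}P(|\hat t|>z_\alpha)\le\alpha .
\]
\end{corollary}

\begin{proof}
Take $h=\max_gH_{gg}$ and $x=z_\alpha\sqrt{1-h}$ in \eqref{eq:announce}. Since
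$z_\alpha^2>3$, this is allowed for small $h$, and the right-hand side tends to
$\alpha$.
\end{proof}

No Lindeberg condition is imposed on the variances. The statistic need not be
asymptotically normal, and $\hat V$ need not be consistent.

As an example, consider difference-in-differences estimation in a balanced
panel. The regressors are a treatment variable together with unit and time
effects, and the clusters are the units. For the treatment coefficient,
$\mathbf w$ is proportional to the doubly demeaned treatment. The unit effects
then contribute zero columns to $\Gamma$, and units with the same treatment path
have the same row. So the column space of $\Gamma$ consists of vectors which are
constant on each such cohort. If every cohort has at least $q\ge2$ units, then
$H_{gg}\le1/q$, and Theorem \ref{thm:reg} gives $q-1$ degrees of freedom under
arbitrary serial correlation.

\subsection{The Behrens--Fisher problem.}

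Let $X_{ji}\sim\mathcal N(\theta_j,\sigma_{ji}^2)$ be independent, for
$j=1,\dots,K$ and $i=1,\dots,n_j$, where $n_j\ge2$. Write $\bar X_j$ and $s_j^2$
for the mean and the unbiased variance of sample $j$. For nonzero constants
$a_1,\dots,a_K$, put
\[
 N=\sum_{j=1}^Ka_j(\bar X_j-\theta_j),\qquad
 V=\sum_{j=1}^Ka_j^2\,\frac{s_j^2}{n_j}.
\]
For $K=2$ and $(a_1,a_2)=(1,-1)$, the ratio $N/\sqrt V$ is the statistic studied
in \cite{MB,Bakirov,IM16}.

\begin{theorem}\label{thm:BF}
Let $\nu=\min_jn_j-1$. For every $x\ge\sqrt{3+2/\nu}$,
\begin{equation}\label{eq:BF}
 \sup_{(\sigma_{ji})}P(N^2>x^2V)=P(|T_\nu|>x).
\end{equation}
In particular, for $0<\alpha\le\alpha_0$, the test with critical value
$t_{\nu,\alpha}$ has size exactly $\alpha$.
\end{theorem}

\begin{proof}
We may take all $\theta_j=0$. Put $q=\nu+1$. Consider a data vector with $m<q$
nonzero entries, of which $m_j$ lie in sample $j$. By the Cauchy--Schwarz
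inequality,
\[
 n_j^2\bar X_j^2\le m_j\sum_iX_{ji}^2=m_j\bigl((n_j-1)s_j^2+n_j\bar X_j^2\bigr).
\]
If $m_j\ge1$, then $(n_j-1)/(n_j-m_j)$ is nonincreasing in $n_j$, and so
\[
 \bar X_j^2\le\frac{m_j(n_j-1)}{n_j-m_j}\cdot\frac{s_j^2}{n_j}
 \le\frac{m_j\nu}{q-m}\cdot\frac{s_j^2}{n_j}.
\]
This is trivially true for $m_j=0$ as well. A second use of the Cauchy--Schwarz
inequality, now over $j$, gives $N^2\le m\nu V/(q-m)$. Thus \eqref{eq:sparse}
holds, and Theorem \ref{thm:main} gives the upper bound in \eqref{eq:BF}.

Equality holds when one of the smallest samples has unit variances and all other
variances are zero. By continuity, the supremum over positive variances is the
same.
\end{proof}

\subsection{Sharpness.}

Neither constant in the threshold $3+2/\nu$ can be lowered. Part (a) below is
known for one sample \cite{BS}, and we include it because the calculation for
part (b) gives it too.

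\begin{proposition}\label{prop:sharp}
For all sufficiently large integers $\nu$, the left-hand side of \eqref{eq:BF}
exceeds the right-hand side in each of the following cases:
\begin{itemize}
\item[(a)] $x=t_{\nu,\alpha}$, with $\alpha\in(\alpha_0,1)$ fixed;
\item[(b)] $x^2=3+\eta/\nu$, with $\eta<2$ fixed.
\end{itemize}
\end{proposition}

\begin{proof}
The proof is given in Appendix \ref{app:sharp}.
\end{proof}

Sparse vectors also determine the correct number of degrees of freedom for an
arbitrary pair $(c,A)$, if a change of scale is allowed.

\begin{corollary}
Suppose that some $y$ satisfies $Ay=0$ and $c\tp y\ne0$. Let $\kappa$ be the
least value of $|y|_0$ among such vectors, and assume $\kappa\ge2$. Then there
are constants $C_1,C_2>0$ such that, for all large $x$,
\[
 P(|T_{\kappa-1}|>C_1x)\le\sup_\sigma P(N^2>x^2V)\le P(|T_{\kappa-1}|>C_2x).
\]
\end{corollary}

\begin{proof}
If $|S|<\kappa$, the kernel of $A_S$ is orthogonal to $c_S$. Hence there is
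$\gamma>0$ with $(c\tp y)^2\le\gamma\,y\tp Ay$ whenever $|y|_0<\kappa$. The pair
$(c,\gamma A)$ then satisfies the sparse bound of order $\kappa$, and Theorem
\ref{thm:main} gives the upper bound with $C_2=\gamma^{-1/2}$.

For the lower bound, take a unit vector $y$ attaining $\kappa$. Let $\sigma_i=1$
on its support and $\sigma_i=0$ elsewhere. Write $Y=Zy+Y^\perp$, where $Y^\perp$
is independent of $Z$ and $\|Y^\perp\|^2\sim\chi^2_{\kappa-1}$. Then
$N=(c\tp y)Z+c\tp Y^\perp$ and $V\le\|A\|\,\|Y^\perp\|^2$. Shifting a centered
Gaussian variable can only increase the probability that it leaves a symmetric
interval. Conditioning on $Y^\perp$, we therefore get
\[
 P(N^2>x^2V)\ge P\bigl((c\tp y)^2Z^2>x^2\|A\|\,\|Y^\perp\|^2\bigr),
\]
which has the required form.
\end{proof}

\subsection{Numerics.}

Table \ref{tab:cv} lists the $5\%$ critical values for $|\hat t|$ given by
Theorem \ref{thm:reg}. Only ordinary Student quantiles are needed to compute
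them.

\begin{table}[ht]
\centering
\begin{tabular}{ccccccccc}
\toprule
$1/h$ & 2 & 3 & 5 & 10 & 20 & 50 & 100 & $\infty$\\
\midrule
$t_{\nu,0.05}/\sqrt{1-h}$ & 17.97 & 5.27 & 3.10 & 2.38 & 2.15 & 2.03 & 1.99 & 1.96\\
\bottomrule
\end{tabular}
\caption{Critical values valid under arbitrary heteroskedasticity, to two
decimals.}
\label{tab:cv}
\end{table}

For small $\nu$, our results extend to levels above $\alpha_0$. Tables of
Student's distribution show that $t_{\nu,0.10}>\sqrt{3+2/\nu}$ for
$\nu=1,\dots,12$. The closest case is $\nu=12$, where the two sides are $1.782$
and $1.780$. Hence the $10\%$ test in Theorem \ref{thm:BF} is valid whenever the
smallest sample has at most $13$ observations, however large the others are. The
numerical result of \cite{IM16} at this level concerns $n_1,n_2\le14$. Our
threshold does not recover its last case, $n_1=n_2=14$.

\section{Future work.}\label{sec:future}

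Three questions are left open. First, Theorem \ref{thm:reg} need not give the
smallest valid critical value for a particular design. Its proof replaces
$\hat V$ by a lower bound, and $1/h$ is at most $G/\mathrm{rank}(\Gamma)$, so it
is conservative when there are many regressors and few clusters. It gives
nothing when some $H_{gg}$ equals $1$. Theorem \ref{thm:main} applies directly
to any positive semidefinite quadratic variance estimator, including the
jackknife, and it would be useful to find the best order in \eqref{eq:sparse}
for such estimators.

Second, we have treated one linear restriction. Proposition \ref{prop:tail}
relies on the relevant quadratic form having a single positive eigenvalue, and a
Wald test of several restrictions would need a different representation.

Third, at levels above our range, Proposition \ref{prop:jensen} still bounds the
size for $x>1$, by a supremum over real $k$. For one sample, the exact size is
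the maximum over integer $k$ \cite{BS}. We do not know the exact size for
several samples at these levels.

\appendix
\section{Appendix}

Lemma \ref{lem:mono} and Proposition \ref{prop:sharp} both rest on a formula for
the sign of $\partial_k\Psi$, which we derive first. Let $R>0$ and
$k>\max(1,R)$, and put $y=(k-R)/(k+Rs)\in(0,1)$. Then
\[
 \partial_k\bigl[(k-1)\log y\bigr]=(1-y)\Bigl(\frac{k-1}{k-R}-L(y)\Bigr),
 \qquad L(y):=\frac{-\log y}{1-y}.
\]
We may differentiate \eqref{eq:Psi} under the integral sign, since
$y^{(k-1)/2}|\log y|$ is bounded, locally uniformly in $k>1$. Using
$1-y=R(1+s)/(k+Rs)$, we obtain
\[
 \partial_k\Psi(k,R)=\frac R{2\pi}\int_0^\infty
 \frac{y^{(k-1)/2}}{\sqrt s\,(k+Rs)}\Bigl(\frac{k-1}{k-R}-L(y)\Bigr)\,ds .
\]
Substitute $u=k/(k+Rs)$, so that $y=y_0u$ with $y_0=1-R/k$. The positive weight
in the integral becomes a constant multiple of $u^{k/2-1}(1-u)^{-1/2}\,du$.
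Therefore $\partial_k\Psi(k,R)$ has the sign of
\begin{equation}\label{eq:J}
 J:=\frac{k-1}{ky_0}-E[L(y_0U)],\qquad U\sim\mathrm{Beta}(k/2,1/2).
\end{equation}

We need two estimates. With $\ell=-\log y$, the partial fraction expansion of
$\coth$ gives
\[
 L(y)=\frac\ell2+\frac\ell2\coth\frac\ell2
 =1+\frac\ell2+\sum_{j\ge1}\frac{2\ell^2}{\ell^2+4\pi^2j^2},
\]
and hence
\begin{equation}\label{eq:L}
 1+\frac\ell2+\frac{\ell^2}{12}-\frac{\ell^4}{720}\le L(y)\le
 1+\frac\ell2+\frac{\ell^2}{12}.
\end{equation}
Next, the mean of $-\log U$ is $\psi((k+1)/2)-\psi(k/2)$, where $\psi$ is the
digamma function. Each further cumulant is obtained by applying $-2\partial_k$.
By Gauss's integral for $\psi$, the $j$-th cumulant equals
\begin{equation}\label{eq:cum}
 \int_0^\infty(2v)^{j-1}\,\frac{e^{-(k-1/2)v}}{\cosh(v/2)}\,dv .
\end{equation}
Throughout the Appendix we write
\[
 t=\frac1{k-1},\qquad b=\frac1{k-1/2}=\frac{2t}{2+t}.
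\]
By \eqref{eq:cum}, the variable $-\log U$ has mean at most $b$ and variance at
most $2b^2$.

\subsection{Proof of Lemma \ref{lem:mono}}\label{app:mono}

The function $yL(y)=\ell/(e^\ell-1)$ increases with $y$. So $y_0J$ decreases
with $y_0$, and it suffices to prove $J>0$ at $R=(3k-1)/(k+1)$. At this point,
\[
 \frac1{y_0}=(1+t)(1+2t),\qquad\frac{k-1}{ky_0}=1+2t .
\]
The positive variable $\ell=-\log(y_0U)$ has variance at most $2b^2$ and mean at
most
\[
 M:=\log(1+t)+\log(1+2t)+b .
\]
By \eqref{eq:J} and \eqref{eq:L},
\[
 12J\ge F:=24t-6M-M^2-2b^2 .
\]
We show that $F>0$ for every $t>0$.

Suppose first that $t\le3$. Let $\zeta$ be the sum of Lebesgue measure on
$[0,1]$, Lebesgue measure on $[0,2]$, and a unit mass at $1/2$. Its moments of
orders $0$, $1$ and $2$ are $4$, $3$ and $13/4$. By the Cauchy--Schwarz
inequality,
\[
 M=\int\frac{t\,\zeta(dv)}{1+vt}=4t-t^2\int\frac{v\,\zeta(dv)}{1+vt}
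 \le4t-\frac{9t^2}{3+13t/4}=\frac{16t(3+t)}{12+13t}.
\]
Substitution gives
\begin{align*}
 F&\ge\frac{216t^2}{12+13t}-\frac{256t^2(3+t)^2}{(12+13t)^2}
 -\frac{8t^2}{(2+t)^2}\\
 &=\frac{8t^3\,(468+375t+31t^2-32t^3)}{(12+13t)^2(2+t)^2}.
\end{align*}
This is positive, since $32t^3\le288t$.

Now suppose that $t\ge3$. Since $b<2$, we have $F\ge F_1(t)$, where
\[
 F_1(t)=24t-6M_1(t)-M_1(t)^2-8,\qquad M_1(t)=\log(1+t)+\log(1+2t)+2 .
\]
From $M_1(3)=2+\log28<5.34$ we get $F_1(3)>3$. For $t\ge3$ we have
$M_1'(t)\le2/t$, and consequently $M_1(t)\le2t$. Thus
\[
 F_1'(t)\ge24-\frac{2(6+4t)}t\ge12,
\]
and $F_1$ stays positive. \qed

\subsection{Proof of Proposition \ref{prop:sharp}}\label{app:sharp}

In a sample of the smallest size $q=\nu+1$, give $q-1$ observations variance
one. Give all remaining observations, in every sample, variance zero. Then
$qN^2/W$ has the law of
\[
 \Bigl(\sum_{i=1}^{q-1}Z_i\Bigr)^2\Big/\sum_{i=1}^{q-1}Z_i^2 .
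\]
In both cases $x$ and $R$ stay bounded as $\nu\to\infty$. For large $\nu$, the
probability in \eqref{eq:BF} is therefore $\Psi(q-1,R)$ at these variances, by
\eqref{eq:R} for an i.i.d.\ sample of size $q-1$. It suffices to show that $J<0$
for all $k\in[q-1,q]$.

Put $\xi=R(k-1)/(k-R)$, so that $1/y_0=1+\xi t$. Uniformly in $k\in[q-1,q]$,
\[
 \xi=x^2+O(\nu^{-2}),\qquad t=\nu^{-1}+O(\nu^{-2}).
\]
By \eqref{eq:cum} and the bound $0\le1-1/\cosh(v/2)\le v^2/8$, the variable
$\ell=\log(1+\xi t)-\log U$ satisfies
\begin{align*}
 E[\ell]&=(\xi+1)t-\tfrac12(\xi^2+1)t^2+O(t^3),\\
 E[\ell^2]&=\bigl((\xi+1)^2+2\bigr)t^2+O(t^3),\qquad E[\ell^4]=O(t^4).
\end{align*}
The first term in \eqref{eq:J} is $(1+\xi t)/(1+t)$. Together with
\eqref{eq:L}, this gives
\[
 J=\frac{\xi-3}2\,t+\frac{(\xi-1)(\xi-6)}6\,t^2+O(t^3).
\]
In case (a), $\xi$ converges to a limit smaller than $3$. In case (b),
$J=(\eta-2)/(2\nu^2)+O(\nu^{-3})$. In both cases $J<0$ for large $\nu$. \qed

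\end{document}
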